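# Optimal Hardness for Common Subsequences and Supersequences using Cyclic Shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given many strings over an alphabet of fixed size $\sigma$, one may ask for their longest common subsequence (LCS) or their shortest common supersequence (SCS). Both problems have trivial $\sigma$-approximations. We show that these are optimal: for every $\sigma\ge2$ and $\varepsilon>0$, it is NP-hard to approximate either problem within $\sigma-\varepsilon$. The reduction builds on an idea from multireference alignment, in which labels are encoded as shifts and checked by overlapping random blocks. Shifts make our hard instances consist of nearly identical strings. A counting argument across scales then shows that rare local defects push every candidate solution down to the quality of the trivial one. The reduction is deterministic and does not use Unique Games.

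## 1 Introduction

Let $y_1,y_2,\dots$ be strings over $\Sigma=\{1,\dots,\sigma\}$, and write $w\sqsubseteq w'$ when $w$ can be obtained from $w'$ by deleting letters. The two problems we study are

$$\mathrm{LCS}=\max\{|z| : z\sqsubseteq y_i\text{ for all } i\},\qquad \mathrm{SCS}=\min\{|z| : y_i\sqsubseteq z\text{ for all } i\}.$$

The alphabet is fixed, and the number of strings is part of the input. LCS is a basic measure of similarity between sequences [Gus97]. SCS is the number of cycles needed to synthesize a batch of DNA strands in parallel, where $\sigma=4$ [MRRY22]. Both problems are NP-hard for binary strings [Mai78, RU81].

Each has a simple approximation algorithm. For LCS, output the longest common subsequence that uses only one letter. Some letter fills a $1/\sigma$ fraction of an optimal solution, so this loses a factor of at most $\sigma$. For SCS, repeat the word $12\cdots\sigma$ as many times as the longest input has letters. This also loses at most $\sigma$. Neither algorithm looks at the order of the letters, yet to our knowledge no better constant is known for any $\sigma$. For two strings, where the issue is running time, the factor $\sigma$ for LCS has been beaten [RS20, AV21, HL23, MR26].

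Strong lower bounds are known when the alphabet grows. Jiang and Li [JL95] showed that LCS is then hard to approximate within a polynomial factor, and SCS within any constant. They left fixed alphabets open. Bhangale, Chakraborty and Kumar [BCK20] obtained super-constant hardness for LCS over alphabets of size $n^{o(1)}$, assuming the Exponential Time Hypothesis. The compendium [CK] records APX-hardness for fixed alphabets, citing a technical report [BDM94] that we have not seen. APX-hardness gives only an unspecified factor above $1$. We prove that the threshold for both problems is exactly $\sigma$ (Theorem 2.1).

The difficulty is that over a small alphabet even unrelated strings of length $n$ typically share about $n/\sigma$ letters. To get a gap of $\sigma$ above this level, a planted solution must use almost all of every input. Each input must still offer the solution a choice, and listing the alternatives one after another wastes too much length.

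Our starting point is the reduction that Bandeira, Charikar, Singer and Zhu [BCSZ14] gave for multireference alignment. They represent the label of a variable by a cyclic shift of a vector, and they plant random blocks that overlap only under the correct relative shift. Their problem is also invariant under a global shift. We use these ideas as follows, although we need none of their theorems. An input string cycles many times through its alternatives, and the planted solution cycles through the symmetric copies of one labeling. A shift by less than one period then selects the right alternative everywhere at once, at negligible cost. Random-like blocks ensure that misaligned strings agree only at the level of chance.

A violated constraint damages only a tiny fraction of the blocks. However, an embedding that falls out of step at one block tends to stay out of step. A cheating solution can resist this by being adapted to several alignments at once. The main step of the proof (Lemma 4.2) shows that each scale of the construction destroys a third of these alignments.

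**Contributions:** We determine the approximation threshold of LCS and SCS over every fixed alphabet, assuming only $\mathsf P\ne\mathsf{NP}$. In particular it is $2$ for binary strings and $4$ for DNA. One construction and one soundness proof cover both problems. The only outside hardness results we use are gap 3-coloring and parallel repetition.

## 2 Hardness of Approximation

**Theorem 2.1.** *Fix $\sigma\ge2$ and $\varepsilon>0$. Given strings over $\Sigma$ and an integer $n$, it is NP-hard to distinguish*

1. *$\mathrm{LCS}\ge(1-\varepsilon)n$ from $\mathrm{LCS}\le(1/\sigma+\varepsilon)n$;*
2. *$\mathrm{SCS}\le(1+\varepsilon)n$ from $\mathrm{SCS}\ge(\sigma-\varepsilon)n$.*

*Hence, unless $\mathsf P=\mathsf{NP}$, neither problem has a polynomial-time approximation with a constant ratio below $\sigma$.*

**Proof.** (outline) We reduce from the covering problem of Lemma 2.2. Its tests prescribe where a long word of blocks is damaged, at each of $T$ nested scales. Section 3 gives the construction and treats Yes instances (Lemma 3.1). Section 4 treats No instances (Theorem 4.3). ∎

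We need three ingredients. The first is a hard problem whose solutions come with a group of symmetries. Write $[M]=\{1,\dots,M\}$, and let $S_3$ be the symmetric group on three letters.

**Lemma 2.2.** *For all $\beta,\rho\in(0,1)$ there is a $k$ such that the following is NP-hard, with $\Gamma_0=S_3^k$. The input is a set $\mathcal E$ of tests, an integer $M$ in unary, and sets $D(e,c)\subseteq[M]$ for $e\in\mathcal E$, $c\in\Gamma_0$. One must distinguish two cases.*

- ***Yes:*** *There are elements $\gamma_e\in\Gamma_0$ and sets $C(g)\subseteq[M]$ of size at most $\beta M$, with $D(e,g\gamma_e)\subseteq C(g)$ for all $e\in\mathcal E$ and $g\in\Gamma_0$.*
- ***No:*** *For every $P\subseteq[M]$ with $|P|\ge\rho M$, at most half of the tests $e$ have some $c$ with $D(e,c)\cap P=\emptyset$.*

**Proof.** See Appendix A. ∎

Duplicating every element of $[M]$ preserves both cases, so we may assume that $M$ exceeds any given constant.

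The second ingredient turns multiplication by $\gamma_e$ into shifts. For a sequence $u=(u_1,u_2,\dots)$ of group elements, write $u\gamma=(u_1\gamma,u_2\gamma,\dots)$.

**Lemma 2.3.** *For every finite solvable group $\Gamma$ and $\eta\in(0,1)$, there are nonempty sequences $u,v$ over $\Gamma$ with $|u|\ge(1-\eta)|v|$ and $u\gamma\sqsubseteq v$ for all $\gamma\in\Gamma$.*

**Proof.** We use induction on $|\Gamma|$. For the trivial group take $u=v=(1)$. Otherwise $\Gamma$ has a normal subgroup $H$ whose quotient is cyclic of order $d>1$, generated by $gH$. Let $u',v'$ work for $H$ and $\eta/2$. For an integer $R\ge 2d/\eta$, form the concatenations

$$u=(u'g^0)(u'g^1)\cdots(u'g^{R-d}),\qquad v=(v'g^0)(v'g^1)\cdots(v'g^{R-1}).$$

Then $|u|/|v|\ge(1-\eta/2)^2\ge 1-\eta$. Given $\gamma$, choose $0\le a<d$ with $\gamma\in g^aH$. The element $h_i=g^i\gamma g^{-i-a}$ lies in $H$, so

$$u'g^i\gamma=(u'h_i)g^{i+a}\sqsubseteq v'g^{i+a}.$$

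Thus part $i$ of $u\gamma$ embeds in part $i+a$ of $v$, for every $i\le R-d$. ∎

The third ingredient replaces the random blocks. A *probe* is a string of length $(1/\sigma+\eta)B$ in the LCS case, and of length $(\sigma-\eta)B$ in the SCS case. A probe $w$ *hits* a block $b\in\Sigma^B$ if $w\sqsubseteq b$ in the LCS case, and if $b\sqsubseteq w$ in the SCS case.

**Lemma 2.4.** *Let $1/\eta\ge10$ be an integer. There is a constant $L=L(\sigma,\eta)$ with the following property, in each of the two cases. For every fixed multiple $Q$ of $\sigma/\eta$ and all large $N$, one can compute in time $\mathrm{poly}(N)$ a multiple $B=O(\log N)$ of $Q$ and blocks $b_1,\dots,b_N\in\Sigma^B$ such that every probe hits $b_j$ for at most $L$ indices $j$.*

**Proof.** See Appendix B. ∎

Such families are list-decodable codes for deletions or insertions, and they are known to exist [GHS20]. We include a short proof for completeness.

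## 3 Reduction

We fix constants in the following order. Take $\eta\le\varepsilon/3$ with $1/\eta\ge10$ an integer, and take $L$ from Lemma 2.4. Choose an integer $T\ge1$, and then $\beta$ and $\rho$, so that

$$2\sigma^2L\,(2/3)^T\le\eta,\qquad \beta=\frac{\eta}{\sigma T},\qquad \rho=\frac{\eta}{4\sigma T}.\tag{1}$$

Lemma 2.2 gives $\Gamma_0$. The group $\Gamma=\Gamma_0^T$ is solvable, so Lemma 2.3 gives sequences $u,v$ over $\Gamma$.

Now take an instance of Lemma 2.2. Apply Lemma 2.4 with $N=M^T$ and $Q=2\sigma T/\eta$, and index the blocks as $b_\lambda$ with $\lambda\in[M]^T$. Put $\Lambda_\tau=M^\tau B$.

Given sets $D_1,\dots,D_T\subseteq[M]$, we define words $W_\tau(\lambda)$ of *level* $\tau$, for $\lambda\in[M]^{T-\tau}$. Start with $W_0(\lambda)=b_\lambda$. For $\tau\ge1$ let

$$W_\tau(\lambda)=w_1w_2\cdots w_M,\qquad w_i=\begin{cases}W_{\tau-1}(\lambda,i)& i\notin D_\tau,\\ \text{the damaged copy of }W_{\tau-1}(\lambda,i)& i\in D_\tau.\end{cases}\tag{2}$$

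The *damaged copy* of a word $w$ of level $\tau$ depends on the problem:

- for LCS it is the empty word;
- for SCS it is $w$ followed by $\sigma\Lambda_\tau$ copies of the letter $1$.

Write $W(D_1,\dots,D_T)$ for the single word of level $T$. Recursive constructions also appear in the gap amplification of [JL95] and, with nested shifts, in the edit distance lower bounds of [AKO10].

Two facts follow by induction on $\tau$. First, enlarging the sets $D_\tau$ replaces $W$ by a subsequence in the LCS case, and by a supersequence in the SCS case. Second,

$$\frac{|W_\tau(\lambda)|}{\Lambda_\tau}=\prod_{s\le\tau}\Big(1-\frac{|D_s|}{M}\Big)\ \ \text{(LCS)},\qquad \frac{|W_\tau(\lambda)|}{\Lambda_\tau}=1+\sigma\sum_{s\le\tau}\frac{|D_s|}{M}\ \ \text{(SCS)}.\tag{3}$$

For $\mathbf e=(e_1,\dots,e_T)\in\mathcal E^T$ and $\mathbf c=(c_1,\dots,c_T)\in\Gamma$, let

$$Y(\mathbf e,\mathbf c)=W\big(D(e_1,c_1),\dots,D(e_T,c_T)\big).$$

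Let $(\mathbf c^1,\dots,\mathbf c^S)$ be the sequence $v$ in the LCS case and the sequence $u$ in the SCS case. The reduction outputs $n=S\Lambda_T$ and the strings

$$y_{\mathbf e}=Y(\mathbf e,\mathbf c^1)\,Y(\mathbf e,\mathbf c^2)\cdots Y(\mathbf e,\mathbf c^S),\qquad \mathbf e\in\mathcal E^T.\tag{4}$$

Since $T$ and $S$ are constants, it runs in polynomial time.

**Lemma 3.1.** *For a Yes instance, $\mathrm{LCS}\ge(1-2\eta)n$ in the LCS case, and $\mathrm{SCS}\le(1+3\eta)n$ in the SCS case.*

**Proof.** For $\mathbf g\in\Gamma$ put $X(\mathbf g)=W(C(g_1),\dots,C(g_T))$. Write $\gamma_{\mathbf e}=(\gamma_{e_1},\dots,\gamma_{e_T})$. The sets defining $X(\mathbf g)$ contain those defining $Y(\mathbf e,\mathbf g\gamma_{\mathbf e})$.

In the LCS case, this gives $X(\mathbf g)\sqsubseteq Y(\mathbf e,\mathbf g\gamma_{\mathbf e})$. Let $x=X(u_1)X(u_2)\cdots$. Since $u\gamma_{\mathbf e}\sqsubseteq v$, we have $x\sqsubseteq y_{\mathbf e}$ for every $\mathbf e$. By (3),

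$$|x|\ge|u|(1-T\beta)\Lambda_T\ge(1-\eta)^2n.$$

In the SCS case, it gives $Y(\mathbf e,\mathbf c)\sqsubseteq X(\mathbf c\gamma_{\mathbf e}^{-1})$. Let $x=X(v_1)X(v_2)\cdots$. Since $u\gamma_{\mathbf e}^{-1}\sqsubseteq v$, we have $y_{\mathbf e}\sqsubseteq x$ for every $\mathbf e$. By (3),

$$|x|\le|v|(1+\sigma T\beta)\Lambda_T\le\frac{1+\eta}{1-\eta}\,n\le(1+3\eta)n.\qquad∎$$

## 4 Soundness

Assume a No instance, and let $z$ be a common subsequence or supersequence of the strings (4). In the LCS case $|z|\le n$ by (3). In the SCS case we may assume $|z|\le\sigma n$, as otherwise there is nothing to prove. We will find one $\mathbf e$ that forces the required bound on $|z|$.

Extend $z$ to all integer positions by a symbol outside $\Sigma$, and write $z(t,t']=z_{t+1}\cdots z_{t'}$. To each word $w$ we attach a *pointer map* $f_w$, which describes greedy embedding.

- For LCS, $f_w(t)$ is the largest $t'\ge t$ with $z(t,t']\sqsubseteq w$. Then $t\le f_w(t)\le t+|w|$.
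- For SCS, let $g_w(t)$ be the smallest $t'\ge t$ with $w\sqsubseteq z(t,t']$, or $\infty$ if there is none. Put $f_w(t)=-g_w(-t)$ and $f_w(-\infty)=-\infty$. Then $f_w(t)\le t-|w|$.

The change of sign makes large values of $f_w$ favorable to $z$ in both problems. In both cases $f_w$ is nondecreasing, and $f_{ww'}=f_{w'}\circ f_w$.

We compare the pointer with slopes that increase slightly from one level to the next:

$$\theta_\tau=\theta_0+\frac{\tau\eta}{T},\qquad \theta_0=\frac1\sigma+\eta\ \ \text{(LCS)},\qquad\theta_0=-(\sigma-\eta)\ \ \text{(SCS)}.$$

Each $\theta_\tau B$ is an integer. For a word $w$ of level $\tau$, or its damaged copy, define the *gain* at $t$ to be $f_w(t)-t-\theta_\tau\Lambda_\tau$. The bounds on $f_w$ above, together with (3), show that

$$\text{the gain of a word of level }\tau\text{ is at most }\sigma\Lambda_\tau,\text{ and that of its damaged copy is at most }0.\tag{5}$$

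Suppose $e_1,\dots,e_\tau$ have been chosen. For $\lambda\in[M]^{T-\tau}$, let $F_\tau(\lambda)$ be the set of integers $t$ at which $W_\tau(\lambda)$ has positive gain for *some* $c_1,\dots,c_\tau\in\Gamma_0$. Here the word is built from the sets $D_s=D(e_s,c_s)$. The potential

$$\Phi_\tau=\sum_{\lambda\in[M]^{T-\tau}}|F_\tau(\lambda)|$$

counts the alignments on which $z$ does better than chance.

**Lemma 4.1.** $\Phi_0\le2\sigma Ln$.

**Proof.** In the LCS case, $t\in F_0(\lambda)$ implies that $0\le t<|z|$ and that the probe $z(t,t+\theta_0B]$ hits $b_\lambda$.

In the SCS case, $t\in F_0(\lambda)$ implies $b_\lambda\sqsubseteq z(-t,-t+(\sigma-\eta)B]$. This window must meet the original string $z$, which leaves at most $|z|+\sigma B\le2\sigma n$ values of $t$. Replacing the extra symbols in the window by the letter $1$ gives a probe that hits $b_\lambda$.

In both cases, Lemma 2.4 shows that each $t$ belongs to at most $L$ of the sets $F_0(\lambda)$. ∎

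The next lemma is the heart of the proof. To gain at level $\tau$, the pointer must climb through a long range of heights. A height that can be passed in two places is counted twice in $\Phi_{\tau-1}$, which is wasteful. If many heights can be passed in only one place, then half of the tests damage one of those places.

**Lemma 4.2.** *For every $1\le\tau\le T$ and every choice of $e_1,\dots,e_{\tau-1}$, there is an $e_\tau$ with $\Phi_\tau\le\frac23\Phi_{\tau-1}$.*

**Proof.** Let $e_\tau$ be uniform in $\mathcal E$. It suffices to show, for each $\lambda\in[M]^{T-\tau}$, that

$$\mathbb E\,|F_\tau(\lambda)|\le\frac23\sum_{i=1}^M|F_{\tau-1}(\lambda,i)|.\tag{6}$$

Write $\Lambda=\Lambda_{\tau-1}$ and $\theta=\theta_{\tau-1}$. Say that $i\in[M]$ *serves* the height $h\in\mathbb Z$ if

$$h+(i-1)\theta\Lambda\in F_{\tau-1}(\lambda,i).$$

This notion does not depend on $e_\tau$. Let $m(h)$ be the number of indices serving $h$. The sum on the right of (6) equals $\sum_hm(h)$.

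A *run* consists of a test $e_\tau$, elements $c_1,\dots,c_\tau$, and a starting point $t$. With $w_1,\dots,w_M$ as in (2), its heights are

$$h_0=t,\qquad h_i=f_{w_1\cdots w_i}(t)-i\theta\Lambda.$$

As long as the heights are finite, $h_i-h_{i-1}$ is the gain of $w_i$ at $h_{i-1}+(i-1)\theta\Lambda$. Step $i$ *crosses* $h$ if $h_{i-1}\le h<h_i$. Runs have two properties.

(a) Each step crosses at most $\sigma\Lambda$ heights. This is the first part of (5).

(b) If step $i$ crosses $h$, then $i\notin D(e_\tau,c_\tau)$ and $i$ serves $h$. The first claim is the second part of (5). For the second, monotonicity gives

$$f_{w_i}\big(h+(i-1)\theta\Lambda\big)\ge f_{w_i}\big(h_{i-1}+(i-1)\theta\Lambda\big)=h_i+i\theta\Lambda>h+(i-1)\theta\Lambda+\theta\Lambda.$$

Partition $\mathbb Z$ into consecutive intervals of the integer length $\ell=\eta\Lambda_\tau/(2T)$. An interval $I$ is *traversed* for $e_\tau$ if some run with this test crosses every height in $I$.

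If $t\in F_\tau(\lambda)$, then some run starting at $t$ ends at

$$h_M>t+(\theta_\tau-\theta)\Lambda_\tau=t+2\ell.$$

That run crosses every height in the interval following the one that contains $t$. Therefore $|F_\tau(\lambda)|$ is at most $\ell$ times the number of traversed intervals. Writing $m(I)=\sum_{h\in I}m(h)$, we see that (6) follows from

$$\ell\cdot\Pr[I\text{ is traversed}]\le\tfrac23\,m(I)\qquad\text{for every }I.\tag{7}$$

This is clear if $I$ is never traversed, or if $m(I)\ge3\ell/2$. In the remaining case, (b) gives $m(h)\ge1$ throughout $I$. So $m(I)\ge\ell$, and more than $\ell/2$ heights of $I$ have exactly one server. Let $P\subseteq[M]$ be the set of servers of these heights. It does not depend on $e_\tau$.

Consider any run that traverses $I$. By (b), it crosses each of these heights at the step given by its unique server. By (a),

$$|P|\ge\frac{\ell}{2\sigma\Lambda}=\frac{\eta M}{4\sigma T}=\rho M.$$

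By (b) again, $D(e_\tau,c_\tau)\cap P=\emptyset$. In a No instance, at most half of the tests $e_\tau$ admit such a $c_\tau$. The left side of (7) is therefore at most $\ell/2\le m(I)/2$. ∎

**Theorem 4.3.** *For a No instance, $\mathrm{LCS}\le(1/\sigma+3\eta)n$ in the LCS case, and $\mathrm{SCS}\ge(\sigma-3\eta)n$ in the SCS case.*

**Proof.** Choose $e_1,\dots,e_T$ in turn by Lemma 4.2, and let $F$ be the single set of level $T$. By Lemma 4.1 and (1),

$$\sigma|F|\le2\sigma^2L(2/3)^Tn\le\eta n.$$

Follow the pointer through $y_{\mathbf e}$ by setting $t_0=0$ and $t_s=f_{Y(\mathbf e,\mathbf c^s)}(t_{s-1})$. In the LCS case $z\sqsubseteq y_{\mathbf e}$ gives $t_S=|z|$. In the SCS case $y_{\mathbf e}\sqsubseteq z$ gives $t_S\ge-|z|$. In particular, all $t_s$ are finite.

Let $a_s=t_s-t_{s-1}-\theta_T\Lambda_T$. If $a_s>0$, monotonicity shows that $Y(\mathbf e,\mathbf c^s)$ has positive gain at every integer of

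$$I_s=[t_{s-1},\,t_{s-1}+a_s).$$

So these integers lie in $F$.

In the LCS case, $I_s\subseteq[t_{s-1},t_s)$, so the intervals are disjoint. In the SCS case, their left endpoints are at least $\Lambda_T$ apart by (3), and their lengths are at most $\sigma\Lambda_T$ by (5). In both cases no integer lies in more than $\sigma$ of them. Hence

$$t_S=\theta_Tn+\sum_{s=1}^Sa_s\le\theta_Tn+\sigma|F|\le(\theta_0+2\eta)n.$$

For LCS this says $|z|\le(1/\sigma+3\eta)n$. For SCS it says $-|z|\le-(\sigma-3\eta)n$. ∎

Since $3\eta\le\varepsilon$, Lemma 3.1 and Theorem 4.3 complete the proof of Theorem 2.1.

Note that $S$ does not enter the bound on the total gain. This matters for the order of the constants: $S$ depends on the group, the group depends on $T$, and $T$ depends only on $\sigma$ and $\eta$.

## 5 Generalizations and Future Work

Lemma 4.2 uses little about strings. It needs monotone maps that compose, a bound on the gain of one step, and a form of damage that prevents gain. It may therefore apply to other problems in which one object must be matched in order against many inputs.

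Our reduction is polynomial, but its exponent grows quickly with $\sigma$ and $1/\varepsilon$. We do not know whether the trivial algorithms can be improved by a lower-order term, or how far $\sigma$ may grow with the input before the threshold changes.

The hard instances are also highly structured. A natural average-case question, in the spirit of [BCSZ14], is whether a semidefinite relaxation can recover a planted common subsequence from inputs obtained by random insertions.

## References

[AKO10] A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.

[AV21] S. Akmal, V. Vassilevska Williams. Improved approximation for longest common subsequence over small alphabets. ICALP 2021.

[BCK20] A. Bhangale, D. Chakraborty, R. Kumar. Hardness of approximation of (multi-)LCS over small alphabet. APPROX 2020.

[BCSZ14] A. S. Bandeira, M. Charikar, A. Singer, A. Zhu. Multireference alignment using semidefinite programming. ITCS 2014. arXiv:1308.5256.

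[BDM94] P. Bonizzoni, M. Duella, G. Mauri. Approximation complexity of longest common subsequence and shortest common supersequence over fixed alphabet. Technical report, University of Milan, 1994.

[CK] P. Crescenzi, V. Kann. A compendium of NP optimization problems.

[FK98] U. Feige, J. Kilian. Zero knowledge and the chromatic number. J. Comput. Syst. Sci. 57, 1998.

[GHS20] V. Guruswami, B. Haeupler, A. Shahrasbi. Optimally resilient codes for list-decoding from insertions and deletions. STOC 2020.

[GMW91] O. Goldreich, S. Micali, A. Wigderson. Proofs that yield nothing but their validity or all languages in NP have zero-knowledge proof systems. J. ACM 38, 1991.

[Gus97] D. Gusfield. *Algorithms on Strings, Trees, and Sequences.* Cambridge University Press, 1997.

[HL23] X. He, R. Li. Approximating binary longest common subsequence in almost-linear time. STOC 2023.

[JL95] T. Jiang, M. Li. On the approximation of shortest common supersequences and longest common subsequences. SIAM J. Comput. 24, 1995.

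[LY94] C. Lund, M. Yannakakis. On the hardness of approximating minimization problems. J. ACM 41, 1994.

[Mai78] D. Maier. The complexity of some problems on subsequences and supersequences. J. ACM 25, 1978.

[MR26] X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702.

[MRRY22] K. Makarychev, M. Rácz, C. Rashtchian, S. Yekhanin. Batch optimization for DNA synthesis. IEEE Trans. Inf. Theory 68, 2022.

[Pet94] E. Petrank. The hardness of approximation: gap location. Comput. Complexity 4, 1994.

[Raz98] R. Raz. A parallel repetition theorem. SIAM J. Comput. 27, 1998.

[RS20] A. Rubinstein, Z. Song. Reducing approximate longest common subsequence to approximate edit distance. SODA 2020.

[RU81] K.-J. Räihä, E. Ukkonen. The shortest common supersequence problem over binary alphabet is NP-complete. Theoret. Comput. Sci. 16, 1981.

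## A NP-hardness of the Covering Problem

We use two published theorems.

- **Gap 3-coloring** [Pet94]. For some $\kappa>0$, it is NP-hard to distinguish 3-colorable graphs from graphs in which every 3-coloring leaves at least a $\kappa$ fraction of the edges monochromatic.
- **Parallel repetition** [Raz98]. If a two-prover game has value at most $1-\kappa'$, then its $k$-fold repetition has value at most $\alpha^k$. Here $\alpha<1$ depends only on $\kappa'>0$ and the sizes of the answer sets.

The symmetry comes from permuting the colors, as in the zero-knowledge protocol of [GMW91] and its use for hardness in [FK98]. The passage from a game to a set system is in the style of [LY94].

**Proof of Lemma 2.2.** Given a graph, order the endpoints of each edge and consider the following game. The referee picks a uniform edge $(v_1,v_2)$ and a uniform $\iota\in\{1,2\}$. The first prover receives the edge and answers with $a\in S_3$, read as the distinct colors $a(1),a(2)$ of its endpoints. The second prover receives $v_\iota$ and answers with a color. They win if that color is $a(\iota)$.

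The second prover's strategy is a coloring, and on a monochromatic edge they lose for at least one $\iota$. So for a No graph the value is at most $1-\kappa/2$.

Let $q$ be a power of $3$ with $2/q\le\beta$, and put $\mu=q\ln(1/\rho)$. Choose $k$ so that $3^k\ge q$ and the $k$-fold game has value at most $1/(16\mu^2)$ on No graphs.

Let $\mathcal E$ be the set of the referee's choices in the $k$-fold game. A test $e$ determines questions $p_1(e)$ and $p_2(e)$. The answer sets are $A_1=\Gamma_0$ and $A_2=\{1,2,3\}^k$. Each $c\in A_1$ has a unique winning partner $\pi_e(c)\in A_2$. Identify $[M]$ with

$$(\mathcal E\times A_1)^{|A_1|/q}\times(\mathcal E\times A_2)^{|A_2|/q},$$

which has polynomial size. An element of $[M]$ *mentions* $(j,p,a)$ if one of its coordinates in part $j\in\{1,2\}$ has the form $(e',a)$ with $p_j(e')=p$. Let $D(e,c)$ be the set of elements that mention $(1,p_1(e),c)$ or $(2,p_2(e),\pi_e(c))$.

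*Yes case.* A proper coloring gives strategies $\alpha_1,\alpha_2$ that always win. For $g\in\Gamma_0$, let $\alpha_1^g,\alpha_2^g$ be obtained by applying the color permutation $g_r$ in the $r$-th repetition. These strategies also always win, and $\alpha_1^g(p)=g\,\alpha_1(p)$.

Put $\gamma_e=\alpha_1(p_1(e))$. Let $C(g)$ be the set of elements that mention some triple $(j,p,\alpha_j^g(p))$. Then $D(e,g\gamma_e)\subseteq C(g)$. A uniform coordinate in part $j$ produces such a mention with probability $1/|A_j|$. A union bound gives $|C(g)|\le2M/q\le\beta M$.

*No case.* Let $|P|\ge\rho M$. Let $\mathcal L_j(p)$ be the set of answers $a\in A_j$ such that no element of $P$ mentions $(j,p,a)$, and put $\mu_j=\mathbb E_e|\mathcal L_j(p_j(e))|$. Each coordinate $(e',a)$ in part $j$ of an element of $P$ satisfies $a\notin\mathcal L_j(p_j(e'))$. Hence

$$\rho\le\prod_{j=1}^2\Big(1-\frac{\mu_j}{|A_j|}\Big)^{|A_j|/q}\le \exp\Big(-\frac{\mu_1+\mu_2}{q}\Big),$$

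so $\mu_1+\mu_2\le\mu$. By Markov's inequality, the two lists of a test have total size above $4\mu$ for at most a quarter of the tests.

Call $e$ *passing* if $D(e,c)\cap P=\emptyset$ for some $c$. In that case $c\in\mathcal L_1(p_1(e))$ and $\pi_e(c)\in\mathcal L_2(p_2(e))$. Let each prover answer with a uniform element of the list for the question received, or arbitrarily if the list is empty. On a passing test whose lists have total size at most $4\mu$, they win with probability at least $1/(4\mu^2)$. The fraction of passing tests is therefore at most

$$\frac14+\frac{4\mu^2}{16\mu^2}=\frac12.\qquad∎$$

## B Blocks

**Lemma B.1.** *In each of the two cases there is a constant $c=c(\sigma,\eta)>0$ with the following property. For all large multiples $B$ of $\sigma/\eta$, there is a distribution on $\Sigma^B$ under which each fixed probe hits the block with probability at most $\exp(-2cB)$.*

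**Proof.** For LCS, take a uniform block and embed the probe greedily. Each new letter of the block matches the next needed letter with conditional probability $1/\sigma$. The hit probability is thus

$$\Pr\big[\mathrm{Bin}(B,1/\sigma)\ge(1/\sigma+\eta)B\big]\le \exp(-2\eta^2B)$$

by Hoeffding's inequality.

For SCS we use blocks with long runs of equal letters. Put $\nu=\eta/(2\sigma^3)$ and $r=\nu^{-2}$, which is an integer. Generate an infinite sequence as follows. The first letter is uniform. Each later letter is resampled uniformly with probability $\nu$, and otherwise repeats its predecessor. The block consists of the first $B$ letters.

Scan a fixed probe, and greedily embed the random sequence in it. The next needed letter evolves as a Markov chain. Let $p$ be its distribution, $\bar p$ the uniform distribution, and $\delta_a$ the point mass at $a$. Reading the letter $a$ yields a match with probability $p(a)$, and changes $p$ to

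$$p'=p+\nu\,p(a)\,(\bar p-\delta_a).$$

Since $x(x-1/\sigma)\ge(x-1/\sigma)/\sigma$ for all real $x$,

$$\|p'-\bar p\|_2^2\le\|p-\bar p\|_2^2-2\nu\,p(a)\Big(p(a)-\frac1\sigma\Big)+\nu^2\le\|p-\bar p\|_2^2-\frac{2\nu}{\sigma}\Big(p(a)-\frac1\sigma\Big)+\nu^2.$$

Sum this over a window of $r$ letters of the probe, using $\|p-\bar p\|_2^2\le1$ at its start. From any initial state, the expected number of matches in the window is at most

$$\frac r\sigma+\frac\sigma\nu=r\Big(\frac1\sigma+\frac{\eta}{2\sigma^2}\Big).$$

Pad the probe to $h$ whole windows, with $hr\le(\sigma-\eta)B+r$. If $B\ge4\sigma r/\eta$, then $hr\le\sigma B$, and the conditional expectations of the match counts sum to at most

$$\Big(1-\frac{\eta}{2\sigma}\Big)B+r\le\Big(1-\frac\eta{4\sigma}\Big)B.$$

A hit requires at least $B$ matches, and each window contributes between $0$ and $r$. By the Azuma–Hoeffding inequality, the hit probability is at most

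$$\exp\Big(-\frac{2(\eta B/4\sigma)^2}{hr^2}\Big)\le\exp\Big(-\frac{\eta^2B}{8\sigma^3r}\Big).\qquad∎$$

**Proof of Lemma 2.4.** For large $N$, choose a multiple $B$ of $Q$ between $(\ln N)/c$ and $2(\ln N)/c$. Under the distribution of Lemma B.1, each probe hits the block with probability at most $N^{-2}$. There are at most $\sigma^{\sigma B}=\mathrm{poly}(N)$ probes.

Choose the blocks one at a time, keeping track of

$$\Psi=\sum_{\text{probes }w}N^{\,\#\{j\,:\ b_j\text{ is already chosen and }w\text{ hits }b_j\}}.$$

A random next block multiplies $\Psi$ by at most $1+1/N$ in expectation. We try all $\sigma^B=\mathrm{poly}(N)$ words and take one that minimizes $\Psi$.

After $N$ steps, $\Psi\le3\sigma^{\sigma B}$. So for $N\ge3$, every probe hits at most

$$\frac{\ln3+\sigma B\ln\sigma}{\ln N}\le1+\frac{2\sigma\ln\sigma}{c}=:L$$

blocks. This constant depends only on $\sigma$ and $\eta$. ∎
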